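\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{alphtheorem}{Theorem}
\renewcommand{\thealphtheorem}{\Alph{alphtheorem}}
\theoremstyle{definition}
\newtheorem*{con}{Conventions}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
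\newcommand{\cH}{\mathcal H}
\newcommand{\Kb}{\overline K}

\title{Hilbert irreducibility for abelian varieties over fraction fields of noetherian domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that abelian varieties have the potential weak Hilbert property over the fraction field of every noetherian domain of dimension at least two, as well as over algebraic and analytic function fields, in all characteristics.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is Hilbert's irreducibility theorem for abelian varieties over fields such as $\CC((x,y))$ and $\Frac\ZZ[[t]]$. The appropriate formulation is due to Corvaja--Zannier \cite{CZ}; we use it in every characteristic.

\begin{definition}
Let $X$ be a normal variety over a field $K$.
\begin{enumerate}
\item A \emph{cover} of $X$ is a finite, surjective, generically \'etale morphism $Y\to X$ with $Y$ integral and normal. It is \emph{ramified} if it is not \'etale.
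\item A subset of $X(K)$ is \emph{strongly thin} if it lies in the union of a proper closed subset and finitely many sets $\pi_i(Y_i(K))$, where the $\pi_i\colon Y_i\to X$ are ramified covers.
\item The \emph{weak Hilbert property} holds for $X$ if $X(K)$ is not strongly thin.
\end{enumerate}
\end{definition}

Javanpeykar proposed the following \cite[Conjecture~1.2]{Jav}.

\begin{conjecture}\label{conj}
Every abelian variety over a Hilbertian field of characteristic zero acquires the weak Hilbert property over some finite extension.
\end{conjecture}

Finitely generated fields were treated in \cite{CDJLZ}, and certain infinite algebraic extensions of them in \cite{BFP1,BFP2}; see \cite{FeJ} for a survey. The main theorem of \cite{Jav} deals with function fields of characteristic zero. It rests on the work of Xie--Yuan \cite{XY1,XY2} on the geometric Bombieri--Lang conjecture, which Gao \cite{Gao1} has since extended to all covers of abelian varieties over such fields.

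There is another classical source of Hilbertian fields. By a theorem of Weissauer \cite{Wei}, \cite[\S15.4]{FrJ}, the fraction field of any noetherian domain of dimension at least two is Hilbertian. Our main result extends the theorem of \cite{Jav} to all of these fields.

\begin{alphtheorem}\label{thm:A}
Let $K$ be one of the following fields, of any characteristic:
\begin{enumerate}
\item the fraction field of a noetherian domain of dimension at least two;
\item a function field over an arbitrary field;
\item the fraction field of an integral affinoid algebra of positive dimension over a complete non-archimedean field;
\item the field of meromorphic functions on a connected complex manifold, provided $K\neq\CC$.
\end{enumerate}
Let $A$ be an abelian variety over $K$. Then $A_L$ has the weak Hilbert property for some separable extension $L/K$ whose degree is bounded in terms of $\dim A$ alone. More precisely, there is a point $P\in A(L)$ generating a Zariski-dense subgroup such that, for every ramified cover $\pi\colon Y\to A_L$, the set
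\[
\{n\in\ZZ : nP\in\pi(Y(L))\}
\]
has density zero.
\end{alphtheorem}

The principal case is (1), in which neither the ring nor the reduction of $A$ is subject to any further condition. The bound on the dimension is optimal: no finite extension of $\QQ_p$ or $\CC((x))$ is Hilbertian, so no variety of positive dimension over these fields has the weak Hilbert property \cite[Proposition~5.5]{BFP2}. The extension $L/K$ cannot be omitted (Example \ref{ex:elliptic}). For the resulting statement on irreducible fibres, see Corollary \ref{cor:fibres}. Our method does not reach arbitrary Hilbertian fields, nor the non-noetherian Krull domains which Weissauer's theorem also allows.

The fields in (1)--(3) embed into what we call \emph{admissible} fields (Definition \ref{def:adm}). These carry a Taylor expansion, and a product formula in which finitely many weights may be negative. Abelian varieties over them have non-negative N\'eron--Tate heights.

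\begin{definition}
Let $A$ be an abelian variety over an admissible field $K$. A subgroup of $A(\Kb)$ is \emph{moving} if its image in every nonzero quotient of $A_{\Kb}$ contains a point of positive N\'eron--Tate height with respect to an ample class.
\end{definition}

\begin{alphtheorem}\label{thm:B}
Let $A$ be an abelian variety over an admissible field $K$, and suppose that $P_1,\dots,P_r\in A(K)$ generate a moving subgroup. For every ramified cover $\pi\colon Y\to A$, the set of $(n_1,\dots,n_r)\in\ZZ^r$ with $\sum n_iP_i\in\pi(Y(K))$ has density zero.
\end{alphtheorem}

A moving subgroup is Zariski-dense, since its image in a nonzero quotient is infinite. Density alone does not suffice in Theorem \ref{thm:B}, as the constant points of \cite[Example~1.6]{Jav} show.

\subsection{The case of elliptic curves}
Over a function field of characteristic zero, elliptic curves are handled by finiteness theorems for curves of higher genus. No such theorem holds over $K=\CC((x,y))$, where every variety with a smooth rational point has a dense set of them \cite{Pop}.

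\begin{example}\label{ex:elliptic}
Let $K=\CC((x,y))$ and let $E\colon w^2=F(u)$ be an elliptic curve over $\CC$.
\begin{enumerate}
\item Every $K$-point of $E$ extends to $\Spec\CC[[x,y]]$. Indeed, it extends after blowing up closed points, and the exceptional curves are rational, hence contracted. Take two ramified covers of $E$ over $\CC$ with disjoint branch loci. By Hensel's lemma each point of $E(K)$ lifts to one of them. Thus $E_K$ fails the weak Hilbert property, although it has many non-constant points.
\item The element $t=y/x$ has height one (Example \ref{ex:adm}). Let $L=K(\sqrt{F(t)})$ and $P=(t,\sqrt{F(t)})$. For $n\ne0$ the coordinate $u(nP)\in\CC(t)$ has degree $n^2$, and so has height $n^2$. Hence $\ZZ P$ is moving, and $E_L$ has the weak Hilbert property by Theorem \ref{thm:B}.
\end{enumerate}
\end{example}

\subsection{Outline of the proof of Theorem \ref{thm:A}}
Let $R\subset Y$ be a component of the ramification divisor and let $D=\pi(R)$. In Section \ref{sec:average} we show that, for most $P$ in a moving subgroup, every lift of $P$ meets $R$ often, whereas $P$ rarely meets a given subvariety of codimension two. In Section \ref{sec:contact} we show that contact of high order between $P$ and $D$ is rare as well. In Section \ref{sec:covers} we prove that an intersection with $R$ forces either contact of high order or a condition of codimension two on the jets of $P$. This gives Theorem \ref{thm:B}. Moving points are constructed in Section \ref{sec:final}.

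Playing intersections with $R$ against tangencies to $D$ is a strategy from Nevanlinna theory \cite{Yam,NWY}, which Gao used over function fields \cite{Gao1}; see also \cite{Gao2}. We replace its analytic input by averaging over many translates, in the spirit of Vojta's treatment of B\"uchi's problem \cite{Voj}. Closures of subgroups in jet spaces come from Buium and Buium--Voloch \cite{Bui,BV}, and non-standard arguments already appear in \cite{Wei}. Case (4) of Theorem \ref{thm:A} has a separate short proof, which adapts the rescaling argument of Xie--Yuan \cite{XY2}.

\begin{con}
Varieties are geometrically integral. A function field over $k$ is a finitely generated transcendental extension of $k$. The upper density of $\Sigma\subset\ZZ^r$ is
$\overline d(\Sigma)=\limsup_n \#(\Sigma\cap[-n,n]^r)/(2n+1)^r$.
``Most'' means ``outside a set of density zero'', and ``almost all'' means ``all but finitely many''. The ring and the residue field of a valuation $v$ are $O_v$ and $\kappa_v$. Throughout, $g=\dim A\geq1$.
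\end{con}

\section{Heights over admissible fields}

\begin{definition}\label{def:adm}
An \emph{admissible field} is a field $K$ with a nonempty family $M$ of nontrivial real valuations, nonzero real weights $(w_v)_{v\in M}$, and a ring homomorphism $\varphi=\sum\varphi_is^i\colon K\to K[[s]]$ with $\varphi_0=\mathrm{id}$, subject to two conditions.
\begin{enumerate}
\item[(a)] Each $f\in K^\times$ satisfies $v(f)=0$ for almost all $v$, and $\sum_v w_v\,v(f)=0$.
\item[(b)] Almost all $v$ are \emph{regular}. This means that $w_v>0$, that $v(K^\times)=\ZZ$, that $\varphi(O_v)\subset O_v[[s]]$, and that the induced map $O_v\to\kappa_v[[s]]$ does not kill a uniformizer.
\end{enumerate}
\end{definition}

For regular $v$, let $e_v\geq1$ be the order in $s$ of the image of a uniformizer. For $f\in O_v$ we then have
\begin{equation}\label{eq:taylor}
\min\{i : v(\varphi_i f)=0\}=e_v\,v(f),\qquad v(\varphi_if)\geq v(f)-i.
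\end{equation}
Define the height on $\PP^n(K)$ by $h(x_0:\dots:x_n)=-\sum_v w_v\min_i v(x_i)$, and put $h(t)=h(1:t)$.

\begin{example}\label{ex:adm}
In each of the following cases we take $\varphi(f)=f(y+s)$. For a prime element $f$, we write $v_f$ for the $f$-adic valuation.
\begin{enumerate}
\item Let $V$ be a complete discrete valuation ring with uniformizer $x$, and let $K=\Frac V[[y]]$. Let $\ord$ be the order valuation of the maximal ideal $(x,y)$. Give $v_f$ the weight $\ord(f)$, and give $\ord$ the weight $-1$. Unique factorization yields (a). (This is the simplest case of Rees's degree formula \cite{Rees}.) We have $h(y/x)=1$.
\item Let $K=k(y)$, with its usual product formula. Here $h(y)=1$.
\item Let $K=\Frac k\langle y\rangle$ with $k$ complete non-archimedean, and fix $c\in k$ with $0<|c|<1$. Let $\nu_1$ and $\nu_c$ be the Gauss valuations of radii $1$ and $|c|$. Give them the weights $1$ and $-1$. Give $v_f$ the weight $\nu_c(f)-\nu_1(f)\geq0$, discarding it if this is zero. Since $\nu_1$ and $\nu_c$ agree on units, (a) holds. We have $h(y/c)=-\log|c|>0$.
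\end{enumerate}
In all three cases almost all $f$ may be taken to be monic polynomials in $y$, by Weierstrass preparation in (1) and (3). Then $f(y+s)$ is monic in $s$, which gives (b).
\end{example}

\begin{lemma}\label{lem:ext}
Every finite extension of an admissible field $K$ is contained in an admissible algebraic extension of $K$, in such a way that $h$ extends to a well-defined function on $\PP^n(\Kb)$.
\end{lemma}
\begin{proof}
Let $K'=K(\theta)$ be finite and separable over $K$. Take all extensions $v'$ of the $v\in M$, with weights $w_v[K'_{v'}:K_v]/[K':K]$. Then (a) follows by taking norms. By Hensel's lemma $\varphi$ extends uniquely to $K'$ with $\varphi_0=\mathrm{id}$. For almost all $v$, the ring $O_v[\theta]$ is finite \'etale over $O_v$ and the $O_{v'}$ are its localizations. Hensel's lemma then gives $\varphi(\theta)\in O_{v'}[[s]]$, and a uniformizer at $v$ remains one at $v'$. This proves (b).

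In characteristic $p$, transport the structure of $K'$ to $K'^{1/p^e}$ by Frobenius and divide the weights by $p^e$. Every finite extension of $K$ lies in such a field, and both constructions preserve $h$.
\end{proof}

\begin{lemma}\label{lem:embed}
Every field $K$ in cases (1)--(3) of Theorem \ref{thm:A} embeds into an admissible field so that some $t\in K$ has $h(t)>0$. For a function field over $k$, any $t$ transcendental over $k$ can be prescribed.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:ext}, it suffices to embed $K$ into a finite extension of a field from Example \ref{ex:adm}, with the indicated element of positive height lying in $K$. In case (2), complete $t$ to a transcendence basis. Case (3) follows from Noether normalization in dimension one, and is otherwise contained in case (1).

In case (1), localize at a prime of height two, so that $K=\Frac S$ with $S$ local of dimension two. Choose a system of parameters $x,y\in S$, taking $x=p$ if $S$ has mixed characteristic $(0,p)$. Let $S'$ be a two-dimensional quotient of the completion of $S$ by a minimal prime. By flatness this prime meets $S$ in zero, so $S\subset S'$. By Cohen's structure theorem \cite[\S29]{Mat}, the ring $S'$ is finite over a subring $V[[y]]$, where $V$ is either $k[[x]]$ or a Cohen ring.
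\end{proof}

Let $K$ be admissible. Apart from positivity, the usual theory of heights uses only condition (a) and estimates at one place at a time, so the signs of the weights play no role in it. We recall what we need; see \cite{Sil}.

An \emph{$M$-constant} is a family of real numbers $(c_v)_{v\in M}$, almost all zero. A closed subscheme $Z$ of a projective $K$-scheme $X$ has local heights $\lambda_{Z,v}\colon X(K)\to[0,\infty]$, which are infinite exactly on $Z(K)$. Up to $M$-constants they are well defined, functorial and increasing in $Z$, and they turn intersections into minima and products of ideals into sums. For almost all $v$ we take $\lambda_{Z,v}$ to be the intersection multiplicity on a fixed model over a finitely generated subring of $K$.

A line bundle $\cL$ has a height $h_\cL$ on $X(\Kb)$, additive and functorial up to $O(1)$. If $Z$ is the zero scheme of a section of $\cL$, then
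\begin{equation}\label{eq:fmt}
h_\cL(x)=\sum_v w_v\lambda_{Z,v}(x)+O(1)\qquad(x\in X(K)\setminus Z).
\end{equation}
For any $Z$ we put $N_Z=\sum_v|w_v|\lambda_{Z,v}$. On an abelian variety, the theorem of the cube and Tate's limit argument write $h_\cL$ as the sum of a quadratic form $q_\cL$, a linear form and a bounded function. The form $q_\cL$ depends linearly on the numerical class of $\cL$. The linear form vanishes if $\cL$ is symmetric.

Positivity survives in the following form.

\begin{lemma}\label{lem:positive}
We have $h\geq0$ on $\PP^n(\Kb)$. Hence, for $\cL$ ample, $h_\cL$ is bounded below and $q_\cL\geq0$.
\end{lemma}
\begin{proof}
We may assume that $x\in\PP^n(K)$. By graded prime avoidance, some form $F$ over $\ZZ$ of degree $a>0$ vanishes neither at $x$ nor at its reductions at the finitely many $v$ with $w_v<0$. Then
\[
a\,h(x)=\sum_v w_v\bigl(v(F(x))-a\min_i v(x_i)\bigr).
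\]
Each bracket is non-negative, and it is zero when $w_v<0$.
\end{proof}

In particular, the condition $q_\cL(P)>0$ does not depend on the ample class $\cL$.

\section{Averaging over translates}\label{sec:average}

In Sections \ref{sec:average}--\ref{sec:covers}, the field $K$ is admissible and $\Gamma=\ZZ^r$, with the supremum norm. Given a homomorphism from $\Gamma$ to a group of points, we use the same letter for an element and its image. A function $F$ on $\Gamma$ is \emph{negligible} if, for each $\varepsilon>0$, most $\gamma$ satisfy $|F(\gamma)|\leq\varepsilon\|\gamma\|^2$.

Counting in large boxes gives the following principle, for $\Sigma\subset\Gamma$ and $\gamma_1,\dots,\gamma_N\in\Gamma$:
\begin{equation}\label{eq:count}
\text{if $\#\{i:\gamma+\gamma_i\in\Sigma\}\leq a$ for most $\gamma$, then $\overline d(\Sigma)\leq a/N$.}
\end{equation}

Let $G$ be a commutative extension of an abelian variety by a vector group $V$, possibly zero. The projective bundle $\overline G=G\times^V\PP(V\oplus K)$ is an equivariant compactification of $G$. Its boundary $\partial$ is a $G$-invariant divisor, relatively ample over the abelian variety.

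\begin{lemma}\label{lem:small}
Let $\Gamma\to G(K)$ have dense image, and let $Z\subsetneq\overline G$ be a closed subscheme.
\begin{enumerate}
\item For each $v\in M$, the function $\lambda_{Z,v}$ is negligible on $\Gamma$.
\item If $Z$ has codimension at least two, then $N_Z$ is negligible on $\Gamma$.
\end{enumerate}
In particular, most $\gamma$ lie outside $Z$, and $N_E-h_E$ is negligible for every effective divisor $E$.
\end{lemma}
\begin{proof}
Translation by a generator of $\Gamma$ changes $\lambda_{\partial,v}$ by at most an $M$-constant. Hence $N_\partial(\gamma)=O(1+\|\gamma\|)$. Adding to $\partial$ a sufficiently ample class from the abelian variety, we get an ample $\cL$ on $\overline G$ with $h_\cL(\gamma)=O(1+\|\gamma\|^2)$.

Let $e=\dim G$. The tuples $(g_0,\dots,g_e)\in G^{e+1}$ for which the translates $Z-g_i$ have a common point in $G$ form a set of dimension at most $e+(e+1)(e-1)<e(e+1)$. Given $N>e$, we can therefore choose $\gamma_1,\dots,\gamma_N\in\Gamma$ such that any $e+1$ of the $Z_i=Z-\gamma_i$ meet only inside $\partial$. It follows that, for all $\gamma$ and $v$,
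\begin{equation}\label{eq:pigeon}
\lambda_{Z,v}(\gamma+\gamma_i)\leq a\lambda_{\partial,v}(\gamma)+c_v\quad\text{for all but at most $e$ indices $i$,}
\end{equation}
with a number $a$ and an $M$-constant $(c_v)$ independent of $\gamma$. The right side is $O(1+\|\gamma\|)$. By \eqref{eq:count}, the set where $\lambda_{Z,v}(\gamma)>\varepsilon\|\gamma\|^2$ has upper density at most $e/N$. Letting $N\to\infty$ proves (1), and with \eqref{eq:fmt} the last assertion.

For (2), note that the translates of $Z$ form a flat family over $G$. So, for $m$ beyond a bound independent of $N$, the number $h^0(Z_i,\cL^m)$ is given by the Hilbert polynomial of $Z$, which is $O(m^{e-2})$. On the other hand $h^0(\overline G,\cL^m)\gg m^e$. For some $m=O(\sqrt N)$ there is thus a divisor $E\in|\cL^m|$ containing every $Z_i$ as a subscheme. Bounding the exceptional terms in \eqref{eq:pigeon} by $\lambda_{E,v}(\gamma)$ and summing over $v$, we obtain for most $\gamma$
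\[
\sum_{i=1}^N N_Z(\gamma+\gamma_i)\leq eN_E(\gamma)+O(1+\|\gamma\|)\leq C\sqrt N\,\|\gamma\|^2,
\]
where $C$ is independent of $N$. By \eqref{eq:count}, the set where $N_Z(\gamma)>\varepsilon\|\gamma\|^2$ has upper density at most $2C/(\varepsilon\sqrt N)$. Let $N\to\infty$.
\end{proof}

Next we determine the heights of lifts. We use the following result, proved in \cite[Theorem~F]{BFJ} in characteristic zero and in \cite[Theorem~6.9]{Cut} over any field.

\begin{theorem}[Diskant inequality]\label{thm:diskant}
Let $\alpha,\beta$ be nef and big classes on an integral projective scheme of dimension $g\geq2$ over a field. Put $a=(\alpha^g)$, $b=(\alpha^{g-1}\cdot\beta)$ and $c=(\beta^g)$. The largest $\tau$ for which $\alpha-\tau\beta$ is pseudo-effective satisfies
\[
\tau\,c^{1/(g-1)}\geq b^{1/(g-1)}-\bigl(b^{g/(g-1)}-a\,c^{1/(g-1)}\bigr)^{1/g}.
\]
\end{theorem}

\begin{proposition}\label{prop:lifts}
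Let $A$ be an abelian variety over $K$ and let $\Gamma\to A(K)$ have dense image. Let $\psi\colon X\to A$ be a surjective, generically finite morphism of degree $d$ from a projective variety. Let $\cM$ be a line bundle on $X$, and put $\cN=\frac1d\psi_*c_1(\cM)\in\mathrm{Pic}(A)_\QQ$. Then there is a negligible function $F$ such that
\[
|h_\cM(x)-q_\cN(P)|\leq F(P)\quad\text{for all $P\in\Gamma$ and all $x\in X(K)$ with $\psi(x)=P$.}
\]
\end{proposition}
\begin{proof}
By linearity we may assume that $\cM$ is ample. Then $\cN$ is ample. Indeed, for $\cL$ ample on $A$ and small rational $\eta>0$, the class $\cM-\eta\psi^*\cL$ is effective, so $\cN-\eta\cL$ is effective and hence nef.

For $N\geq1$, let $Q$ be the quotient of $A^N$ by the diagonal, and let $W$ be the generic fibre of the natural map $\theta\colon X^N\to Q$. It is integral of dimension $g$. On $X^N$ consider the nef classes
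\[
\alpha=\frac1N\sum_i\mathrm{pr}_i^*\cM,\qquad \beta=\frac1N\sum_i\mathrm{pr}_i^*\psi^*\cN.
\]
Expand $(\alpha^j\cdot\beta^{g-j}\cdot W)$ as an average of $N^g$ terms. Each term is the degree over $Q$ of an exterior product $z_1\times\dots\times z_N$, where $z_i$ is the product of the classes taken from the $i$-th factor. Since the diagonal is a fibre of $A^N\to Q$, this degree is the intersection number $(\psi_*z_1\cdots\psi_*z_N)$ on $A$. An unused factor has $\psi_*z_i=d[A]$, and a factor used once has $\psi_*z_i=d\cN$. Thus every term is $O(d^N)$, and the terms with $g$ distinct indices equal $d^N(\cN^g)$. Consequently
\[
d^{-N}(\alpha^j\cdot\beta^{g-j}\cdot W)=(\cN^g)+O(1/N)\qquad(0\leq j\leq g).
\]
Fix a rational $\varepsilon\in(0,1)$. By Theorem \ref{thm:diskant}, or by comparing degrees if $g=1$, we can fix $N$ such that $\alpha-(1-\varepsilon)\beta$ and $\beta-(1-\varepsilon)\alpha$ are big on $W$.

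A multiple of the first class has a nonzero section on $W$. For a suitable dense open $U\subset Q$, it extends to a section $\sigma$ on $\theta^{-1}(U)$ whose zero scheme meets every fibre in dimension less than $g$. Suppose that $(\gamma_1,\dots,\gamma_N)\in\Gamma^N$ maps into $U$. The corresponding fibre of $\theta$ maps to $A$ by $(x_i)\mapsto\psi(x_1)-\gamma_1$, and the zero scheme of $\sigma$ on it maps into a closed subscheme $Z\subsetneq A$. Apply \eqref{eq:fmt} to $\sigma$ on this fibre. The terms with $w_v>0$ are non-negative, and the finitely many others are controlled by Lemma \ref{lem:small}(1) for $Z$. Hence there is a negligible $F_0$ such that
\[
\sum_{i=1}^N\bigl(h_\cM(x_i)-(1-\varepsilon)h_\cN(P+\gamma_i)\bigr)\geq-F_0(P)
\]
whenever $x_i\in X(K)$ and $\psi(x_i)=P+\gamma_i$ for all $i$.

Let $\Sigma$ be the set of $P\in\Gamma$ which have a lift $x\in X(K)$ with $h_\cM(x)-(1-\varepsilon)h_\cN(P)<-\varepsilon\|P\|^2$. We have shown that, for most $P$, not all of the $P+\gamma_i$ lie in $\Sigma$. By density, for any $N'\geq N$ there is a sequence of $N'$ elements of $\Gamma$ all of whose $N$-term subsequences map into $U$. Then \eqref{eq:count} gives $\overline d(\Sigma)\leq N/N'$, so $\Sigma$ has density zero.

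The second big class shows in the same way that, for most $P$, all lifts $x$ satisfy $h_\cN(P)-(1-\varepsilon)h_\cM(x)\geq-\varepsilon\|P\|^2$. As $\varepsilon$ is arbitrary, the proposition follows.
\end{proof}

\section{Jets and contact with a divisor}\label{sec:contact}

Let $A$ be an abelian variety over $K$ and let $\Gamma\to A(K)$ have dense image.

For a quasi-projective $K$-scheme $X$, let $J_m(X)$ be the Weil restriction to $K$ of $X\otimes_{K,\varphi}K[s]/(s^{m+1})$; see \cite{MS}. Applying $\varphi$ to coordinates defines $j_m\colon X(K)\to J_m(X)(K)$. The functor $J_m$ preserves products and closed immersions. The same construction works over $O_v$ for regular $v$.

The group $J_m(A)$ is smooth and commutative, and the kernel of $J_m(A)\to A$ is a successive extension of vector groups. Let $H_m\subset J_m(A)$ be the Zariski closure of $j_m(\Gamma)$. It is a smooth subgroup, $H_0=A$, and the maps $H_{m+1}\to H_m$ are surjective. Its structure depends on the characteristic.
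\begin{itemize}
\item In characteristic zero, $H_m$ is an extension of $A$ by a vector group.
\item In characteristic $p$, the map $H_m\to A$ is finite. Indeed, multiplication by some $p^e$ on $J_m(A)$ factors through $A$. Its image is an abelian variety which is finite over $A$ and contains $j_m(p^e\Gamma)$.
\end{itemize}
So Lemma \ref{lem:small} applies to $H_m$. In the second case we apply it on each connected component and the corresponding coset in $\Gamma$.

Let $D\subset A$ be a geometrically integral divisor, and let $E_m$ be its pull-back to $H_m$. For almost all $v$, the points $j_m(P)$ are all $v$-integral, and their local height with respect to $H_m\cap J_m(D)$ is $\min_{i\leq m}v(\varphi_i(f(P)))$, where $f$ is an equation of $D$ near the reduction of $P$. By \eqref{eq:taylor}, this is positive exactly when $e_v\lambda_{D,v}(P)>m$. We regard $e_v\lambda_{D,v}(P)$ as the order of contact of $P$ with $D$ at $v$.

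\begin{lemma}\label{lem:notinvariant}
If $q_D$ is not identically zero on $\Gamma$, then for some $m$ the support of $E_m$ is not contained in $J_m(D)$.
\end{lemma}
\begin{proof}
Assume the contrary. Let $v$ be any regular place at which $A$ extends to an abelian scheme $\cA$ over $O_v$, and let $\cD\subset\cA$ be the closure of $D$. Fix $m$, and let $\cH$ be the closure of $H_m$ in $J_m(\cA)$. It is a flat group scheme over $O_v$.

Let $n$ be invertible in $O_v$. The quotient $J_m(A)/H_m$ is unipotent, so $H_m$ contains $J_m(A)[n]$. Hence $\cH$ contains $J_m(\cA)[n]=J_m(\cA[n])\cong\cA[n]$. The union of these torsion subgroups is dense in the special fibre of $\cA$. Therefore the special fibre of $\cH$, and thus each of its components, surjects onto that of $\cA$.

It follows from the principal ideal theorem that no component of the preimage of $\cD$ in $\cH$ lies in the special fibre. This preimage is then set-theoretically the closure of $E_m$, and so it is contained in $J_m(\cD)$.

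Consequently, if $P\in\Gamma$ meets $\cD$ at $v$, then its order of contact exceeds every $m$, which means that $P\in D$. So for $P\notin D$ the number $\lambda_{D,v}(P)$ vanishes outside a finite set of places independent of $P$. By Lemma \ref{lem:small}(1), the function $h_D$ is negligible. This forces $q_D=0$ on $\Gamma$, a contradiction.
\end{proof}

Let $\rho_m$ be the proportion of the irreducible components of $(E_m)_{\Kb}$ which lie in $J_m(D)$.

\begin{lemma}\label{lem:proportion}
If $q_D$ is not identically zero on $\Gamma$ and $D$ has finite stabilizer in $A$, then $\inf_m\rho_m=0$.
\end{lemma}
\begin{proof}
In characteristic zero $E_m$ is geometrically irreducible, and Lemma \ref{lem:notinvariant} gives $\rho_m=0$ for some $m$. Now let the characteristic be positive, and suppose that $\rho_m\geq\rho>0$ for all $m$.

Let $\Lambda_m$ be the finite kernel of $H_m(\Kb)\to A(\Kb)$. It acts transitively on the geometric components of $E_m$. Let $\Omega$ be an algebraic closure of $\Kb(D)$, and let $T_m\subset H_m(\Omega)$ be the fibre over the generic point of $D$. This is a $\Lambda_m$-torsor, and the proportion of its points lying in $J_m(D)$ is $\rho_m$.

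The group $\Lambda=\varprojlim\Lambda_m$ surjects onto each $\Lambda_m$. Its elements are morphisms $\Spec\Kb[[s]]\to A$ compatible with $\varphi$ which send the closed point to $0$. Since $\Kb[[s]]$ is a domain, an element of $\Lambda$ which factors through a finite subscheme of $A$ is zero. In particular $\Lambda$ is torsion-free.

Suppose that $\Lambda\neq0$. Then we can choose distinct $c_1,\dots,c_N\in\Lambda$ with $N>1/\rho$. For each $m$, two of the sets $\{\ell\in T_m:\ell+c_i\in J_m(D)\}$ intersect. One pair of indices works for infinitely many $m$, hence for all $m$. An inverse limit of nonempty finite sets is nonempty, so we obtain $\ell\in\varprojlim T_m$ and $0\neq c\in\Lambda$ such that $\ell$ and $\ell+c$ are both $\Omega[[s]]$-points of the integral scheme
\[
D^\varphi=D\otimes_{K,\varphi}\Kb[[s]].
\]
The arc $\ell$ sends the closed point to the generic point of the special fibre of $D^\varphi$, and it sends the generic point into the generic fibre. It is therefore dominant. Thus translation by $c$ preserves $D^\varphi$, and $c$ factors through the finite stabilizer of $D$. This gives $c=0$, a contradiction.

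Hence $\Lambda=0$. Each $E_m$ is then geometrically irreducible, so $\rho_m=1$ for all $m$. This contradicts Lemma \ref{lem:notinvariant}.
\end{proof}

\begin{proposition}\label{prop:contact}
Suppose that $q_D$ is not identically zero on $\Gamma$, and that the reduced identity component $B$ of the stabilizer of $D_{\Kb}$ is defined over $K$. For every $\eta>0$ there is an $m$ such that
\[
\sum_{v\ \mathrm{regular},\ e_v\lambda_{D,v}(P)>m}w_v\lambda_{D,v}(P)\leq\eta\|P\|^2
\]
for all $P\in\Gamma$ outside a set of upper density at most $\eta$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:small}(1) we may ignore any finite set of places. Since $D$ is the pull-back of a divisor on $A/B$, we may thus assume that its stabilizer is finite.

Write $E_m=E'+E''$, where $E'$ collects the components lying in $J_m(D)$, with their multiplicities. Then $Z=E''\cap J_m(D)$ has codimension at least two in $H_m$. Consider a place $v$ in the sum, outside a finite set depending only on $m$, and put $\lambda=\lambda_{D,v}(P)$. By \eqref{eq:taylor}, the local height of $j_mP$ with respect to $H_m\cap J_m(D)$ is at least $\max(1,\lambda-m)\geq\lambda/(m+1)$. As $\lambda_{E'',v}(j_mP)\leq\lambda$, it follows that
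\[
\lambda=\lambda_{E',v}(j_mP)+\lambda_{E'',v}(j_mP)\leq\lambda_{E',v}(j_mP)+(m+1)\lambda_{Z,v}(j_mP).
\]
By Lemma \ref{lem:small}(2), the sum in the statement is at most $N_{E'}(j_mP)$ plus a negligible function. In characteristic zero we choose $m$ with $E'=0$ and are done.

In characteristic $p$, let $\rho^{(i)}$ be the proportion of the geometric components of $E_m$ on the $i$-th connected component of $H_m$ which belong to $E'$. The group $\Lambda_m$ permutes the geometric components of $E_m$ transitively and preserves multiplicities. Hence the $\rho^{(i)}$ have average $\rho_m$, and $E'$ is numerically equivalent to $\rho^{(i)}E_m$ on the $i$-th component. On the corresponding coset in $\Gamma$, the function $N_{E'}(j_mP)-\rho^{(i)}q_D(P)$ is therefore negligible. The cosets with $\rho^{(i)}>\sqrt{\rho_m}$ have total density at most $\sqrt{\rho_m}$. Now use Lemma \ref{lem:proportion} to make $\rho_m$ small enough.
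\end{proof}

\section{Ramified covers}\label{sec:covers}

\begin{lemma}\label{lem:basechange}
Let $Y\to A$ be a ramified cover of an abelian variety over a field $k$, and let $k'/k$ be any extension. The normalization of each irreducible component of $Y_{k'}$ is a ramified cover of $A_{k'}$.
\end{lemma}
\begin{proof}
We may assume that $k'$ is algebraically closed. Over a separable closure $k^s$ of $k$, the components are normal and conjugate, so all are ramified. Passing from $k^s$ to $\overline k$ does not change the category of finite \'etale covers of $A$ or of its open subsets. Hence an \'etale cover of an open subset which does not extend to one of $A$ over $k^s$ does not do so over $\overline k$. Finally, passing from $\overline k$ to $k'$ preserves integrality, normality and failure to be \'etale.
\end{proof}

We keep the notation of Section \ref{sec:contact}. The next result allows wild ramification.

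\begin{proposition}\label{prop:local}
Let $\pi\colon Y\to A$ be a cover, and let $R\subset Y$ be a prime divisor with $\pi(R)=D$ at whose generic point $\pi$ is not \'etale. Fix $m$. There are a finite set $M_0\subset M$, containing all non-regular places, and finitely many closed subsets $Z_a\subset H_{n_a}$ of codimension at least two, with the following property. If $y\in Y(K)$ lies over $P\in\Gamma$, and $v\notin M_0$ satisfies
\[
\lambda_{R,v}(y)>0\quad\text{and}\quad e_v\lambda_{D,v}(P)\leq m,
\]
then $\lambda_{Z_a,v}(j_{n_a}P)>0$ for some $a$.
\end{proposition}
\begin{proof}
Suppose not. The finite data $i=(M_0,\{Z_a\})$ form a directed set, and for each $i$ there is a counterexample $(y_i,P_i,v_i)$. Choose an ultrafilter on this directed set containing all its tails. Let $K^*$ be the ultrapower of $K$, and let $O\subset K^*$ be the ultraproduct of the $O_{v_i}$. Then $O$ is a valuation ring containing $K$. Applying the $\varphi_n$ componentwise gives a ring homomorphism $\varphi^*\colon K^*\to K^*[[s]]$ with $\varphi^*(O)\subset O[[s]]$. The $y_i$ and $P_i$ define points $y^*\in Y(O)$ and $P^*\in A(O)$, and the $j_nP_i$ define $j_nP^*\in H_n(O)$.

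The centre of $y^*$, that is, the image of the closed point of $\Spec O$, lies in $R$. The centre $\xi_n$ of $j_nP^*$ lies in $E_n$ and in no closed subset of codimension two. So $\xi_n$ is a generic point of $E_n$, and the centre of $y^*$ is the generic point of $R$. Since $P_i\notin D$, the local homomorphisms $\mathcal O_{H_n,\xi_n}\to O$ and $\mathcal O_{Y,R}\to O$ of valuation rings are injective. We may thus regard $K(Y)$ and the fields $F_n=\Frac\mathcal O_{H_n,\xi_n}$ as subfields of $K^*$. Note that $F_0=K(A)$. Put $F=\bigcup F_n$.

Extend $O$ to an algebraic closure of $K^*$. Let $F^s$ be the separable closure of $F$ in it, with the induced valuation ring $O^s$ and maximal ideal $\mathfrak m$. We claim that the inertia group of $F$ surjects onto that of $F_0$.
\begin{itemize}
\item In characteristic zero the maps $H_n\to A$ are smooth. So $O\cap F$ and $O\cap F_0$ are discrete valuation rings of residue characteristic zero with a common uniformizer. Both inertia groups are identified with $\widehat\ZZ(1)$ by their action on its roots.
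\item In characteristic $p$, the map $H_n\to A$ is a radicial morphism followed by an \'etale one. So $F$ is purely inseparable over a subfield of the inertia field of $F_0$.
\end{itemize}
This proves the claim. Since $\pi$ is not \'etale along $R$, some $\sigma$ in the inertia group of $F$ does not fix $K(Y)$ pointwise.

Choose an affine open $\Spec S\subset A$ meeting $D$, on which $D$ is defined by one equation $f$, and such that $\pi$ is \'etale over $\Spec S[1/f]$. Let $\Spec S'$ be its preimage in $Y$, so that $S'\subset O$. For $b\in S$, the coefficients of $\varphi^*(b)$ are coordinates of the points $j_nP^*$. Thus $\varphi^*(F_0)\subset F[[s]]$. Hensel's lemma, applied to a primitive element of the separable extension $K(Y)/F_0$, gives $\varphi^*(K(Y))\subset F^s[[s]]$. We obtain two homomorphisms
\[
\varphi^*,\ \sigma\circ\varphi^*\colon S'\longrightarrow O^s[[s]],
\]
where $\sigma$ acts on coefficients. They agree on $S$, and they agree modulo the prime ideal $\mathfrak p=\mathfrak m[[s]]$. Moreover $\varphi^*(f)\notin\mathfrak p$: by \eqref{eq:taylor} and the bound on the order of contact, one of its first $m+1$ coefficients is a unit.

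Let $\mathfrak a\subset\mathfrak p$ be the ideal generated by the differences of the two homomorphisms. It is generated by the image of the finitely generated ideal $I=\ker(S'\otimes_SS'\to S')$. A power of $f$ kills $I/I^2=\Omega_{S'/S}$, so $\mathfrak a_{\mathfrak p}=\mathfrak a_{\mathfrak p}^2$. Nakayama's lemma gives $\mathfrak a_{\mathfrak p}=0$, and then $\mathfrak a=0$ because $O^s[[s]]$ is a domain. Comparing constant terms shows that $\sigma$ fixes $S'$ pointwise, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The points $P_i$ define a homomorphism $\Gamma=\ZZ^r\to A(K)$ with dense image. Most $P\in\Gamma$ lie outside the branch locus. By Lemmas \ref{lem:ext} and \ref{lem:basechange} we may enlarge $K$, and assume that $Y$ is geometrically integral and geometrically normal. By purity of the branch locus, $\pi$ fails to be \'etale along a prime divisor $R$. Enlarging $K$ again, we assume that $R$ and $D=\pi(R)$ are geometrically integral, and that the reduced identity component $B$ of the stabilizer of $D$ is defined over $K$.

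The divisor $D$ is the pull-back of an ample divisor on $A/B\neq0$. Since $\Gamma$ is moving, $q_D$ is a nonzero positive semi-definite form on $\Gamma$.

Let $d=\deg\pi$. Apply Proposition \ref{prop:lifts} to the blow-up of $Y$ along $R$ and its exceptional Cartier divisor, whose push-forward to $A$ is a positive integer multiple of $D$. With \eqref{eq:fmt}, this gives a negligible $F_1$ such that every $y\in Y(K)$ above a point $P\in\Gamma$ satisfies
\begin{equation}\label{eq:lower}
N_R(y)\geq q_D(P)/d-F_1(P).
\end{equation}

Suppose that the set of $P\in\Gamma$ which lift to $Y(K)$ has upper density $\delta>0$. Choose $0<\eta<\delta/3$ so small that the set where $q_D(P)<2d\eta\|P\|^2$ has upper density less than $\delta/3$. Take $m$ from Proposition \ref{prop:contact}, and then $M_0$ and the $Z_a$ from Proposition \ref{prop:local}. Enlarge $M_0$ so that, outside it, the local heights involved are intersection multiplicities and $\lambda_{R,v}(y)\leq\lambda_{D,v}(P)$.

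We split $N_R(y)$ into three parts. The places in $M_0$ contribute a negligible amount, by Lemma \ref{lem:small}(1) for $D$. The other places with $e_v\lambda_{D,v}(P)\leq m$ contribute at most $m\sum_aN_{Z_a}(j_{n_a}P)$, which is negligible by Lemma \ref{lem:small}(2). The remaining places contribute at most $\eta\|P\|^2$, outside a set of upper density at most $\eta$.

Together with \eqref{eq:lower}, this shows that $\eta\|P\|^2$ is bounded by a negligible function on a set of upper density at least $\delta/3$. This is impossible.
\end{proof}

\section{Moving points}\label{sec:final}

\begin{lemma}\label{lem:moving}
Let $A$ be an abelian variety over an admissible field $K$, with a very ample line bundle $\cL$. Let $C\subset A$ be a smooth geometrically integral curve cut out by $g-1$ sections of $\cL$, and let $u\colon C\to\PP^1$ satisfy $u^*\mathcal O(1)=\cL|_C$. Let $t\in K$ have $h(t)>0$, and let $P_n\in C(\Kb)$ satisfy $u(P_n)=t^n$. Then $\ZZ P_n$ is moving for all large $n$.
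\end{lemma}
\begin{proof}
We have $h_\cL(P_n)=nh(t)+O(1)\to\infty$. By Lemma \ref{lem:positive}, the height of a class of positive degree on $C$ is bounded below. Hence
\[
h_\cN(P_n)/h_\cL(P_n)\longrightarrow(\cN\cdot\cL^{g-1})/(\cL^g)
\]
for every line bundle $\cN$ on $A_{\Kb}$. Applying this to symmetric $\cN$, we see that the linear forms $\cN\mapsto q_\cN(P_n)/h_\cL(P_n)$ on $\mathrm{NS}(A_{\Kb})_{\mathbb R}$ converge to a form which is positive on every nonzero nef class. The nef cone has a compact base, so for large $n$ we have $q_\cN(P_n)>0$ for all nonzero nef $\cN$. These include the pull-backs of ample classes on nonzero quotients.
\end{proof}

We can now deduce the main result.

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Zarhin's trick \cite{Zar}, the variety $A'=(A\times A^\vee)^4$ has a principal polarization over $K$. Six times this polarization is the class of a very ample line bundle $\cL$ over $K$, of degree $c=6^{8g}(8g)!$. As $K$ is infinite, Bertini's theorem provides $C\subset A'$ and $u$ over $K$ as in Lemma \ref{lem:moving}, with $u$ separable of degree $c$.

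\emph{Cases (1)--(3).} Choose an admissible field $K'\supset K$ and $t\in K$ as in Lemma \ref{lem:embed}. For large $n$, the point $t^n$ is not a branch point of $u$. A point $P_n$ above it is then defined over a separable extension $L/K$ of degree at most $c$. By Lemma \ref{lem:moving} it generates a moving subgroup if $n$ is large, and so does its image $P\in A(L)$ under a projection $A'\to A$.

Enlarge $K'$ so that it contains $L$. Given a ramified cover $Y\to A_L$, Lemma \ref{lem:basechange} lets us apply Theorem \ref{thm:B} to the normalized components of $Y_{K'}$. This proves the statement on density zero. By Lemma \ref{lem:small}, the multiples of $P$ in a proper closed subset also have density zero. Hence $\ZZ P$ is not strongly thin.

\emph{Case (4).} We may arrange that $0\in C$, that $u(0)=0$, and that $u$ is \'etale at $0$. Spread all of this out over a finitely generated subring $S\subset K$ containing a non-constant function $t$. Choose a point $b_0$ of the manifold at which the generators of $S$ are holomorphic, and subtract a constant from $t$ so that $t(b_0)=0$. By the inverse function theorem, near $b_0$ there is a holomorphic section $P_n$ of $C$ with $u(P_n)=t^n$ and $P_n(b_0)=0$. By Lemmas \ref{lem:embed} and \ref{lem:moving} for the function field $\CC(S)$, it generates a dense subgroup for large $n$. Fix such an $n$, put $L=K(P_n)$, and let $P\in A(L)$ be the image of $P_n$. Then $[L:K]\leq c$, and $L$ consists of meromorphic functions on a small ball $U$ around $b_0$.

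Over $U$, the family of groups $A_b$ is real-analytically isomorphic to $U\times T$, where $T$ is a real torus. The section $P$ becomes a real-analytic map $\beta\colon U\to T$ with $\beta(b_0)=0$. Let $Y\to A_L$ be a ramified cover. We may assume that $Y$ is geometrically integral, as otherwise $Y(L)$ lies over the branch locus. For $b$ outside a meagre subset of $U$, evaluation at $b$ embeds into $\CC$ a countable field of definition of $A$, $P$ and $Y\to A$. For such $b$, the point $P(b)$ generates a dense subgroup of $A_b$, and $Y_b\to A_b$ is a ramified cover.

Let $T'\subsetneq T$ be a subtorus. The points $b$ at which $T'$ is a complex subtorus of $A_b$ and $d\beta_b$ has image in $\mathrm{Lie}\,T'$ form a real-analytic subset of $U$. It is a proper subset, since otherwise $\beta(U)\subset T'$ and no $P(b)$ would generate a dense subgroup. There are countably many $T'$. So we can choose $b$ as above, and a tangent vector $\xi$ at $b$, such that $d\beta_b(\xi)$ is tangent to no proper abelian subvariety of $A_b$.

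Suppose that infinitely many $jP$ lift to points $y_j\in Y(L)$. Along a subsequence $j\beta(b)$ tends to some $a\in T$. The holomorphic maps $z\mapsto(jP)(b+z\xi/j)$ then converge locally uniformly on $\CC$ to $z\mapsto a+d\beta_b(z\xi)$, which is a Zariski-dense entire curve in $A_b$. Since $Y\to A$ is finite, the $y_j$ are holomorphic on a fixed neighbourhood of $b$, and the maps $z\mapsto y_j(b+z\xi/j)$ are locally equicontinuous. A subsequence converges to a Zariski-dense entire curve in $Y_b$.

However, a ramified cover of a complex abelian variety has positive Kodaira dimension \cite{Kaw}, and a finite cover of positive Kodaira dimension has no Zariski-dense entire curve \cite[Main Theorem]{NWY}. So only finitely many multiples of $P$ lift, and we conclude as before.
\end{proof}

\begin{corollary}\label{cor:fibres}
Let $L$ and $P$ be as in Theorem \ref{thm:A}. Let $\pi\colon Y\to A_L$ be a cover which factors through no \'etale cover of $A_L$ of degree greater than one. Then $\pi^{-1}(nP)$ is integral for most $n\in\ZZ$.
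\end{corollary}
\begin{proof}
Let $\widehat Y$ be the Galois closure, with group $G$, and write $Y=\widehat Y/H$. Let $G_0$ be the normal subgroup generated by the inertia groups. The hypothesis says that $G_0H=G$. For most $n$, the point $nP$ lies outside the branch locus and lifts to none of the ramified covers of the form $\widehat Y/H'$. It does lift to the quotient of $\widehat Y$ by its decomposition group, so that quotient is \'etale. The decomposition group therefore contains $G_0$, and so it acts transitively on $G/H$.
\end{proof}

\end{document}
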